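# Sharp stability in the double cap theorem, the complex double cap conjecture, and a Kruskal–Katona theorem for Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ibiapina, Gomes, Pio, Belo and Ferreira recently proved that the double cap is the largest measurable subset of a real sphere with no orthogonal pair. We strengthen this bound by a remainder term proportional to the squared distance from the nearest double cap, and show that the exponent 2 is optimal. We prove the same result on complex and quaternionic spheres. In particular, the maximum density in $\mathbb C^n$ is $2^{1-n}$, as conjectured by Montina. These results are the rank-one case of a sharp inequality for families of subspaces, which also gives Erdős–Ko–Rado and Kruskal–Katona theorems for real, complex and quaternionic Grassmannians.

## 1. Introduction

### 1.1. Previous results

Witsenhausen [15] asked for the supremum $\alpha_n$ of the normalized measures of subsets of $\mathbb S^{n-1}\subset\mathbb R^n$ with no orthogonal pair, and proved $\alpha_n\le 1/n$. Kalai [11] conjectured that two opposite open caps of radius $\pi/4$ are optimal. For $n=3$ the successive upper bounds were $0.313$ [6], $0.30153$ [5], $0.2977$ [1], and the bound $0.2953$ of Czifra, Dúcz, Matolcsi, Varga and Zsámboki [4].

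In October 2026, Ibiapina, Gomes, Pio, Belo and Ferreira [10] proved the conjecture for all $n\ge3$. Thus $\alpha_3=1-1/\sqrt2$, and the numerical bound cannot be lowered further. They showed more generally that caps minimize the measure of the orthogonal neighbourhood in $\mathbb{RP}^{n-1}$, extending the convex case of Gao, Hug and Schneider [7]. They also proved uniqueness and *qualitative* stability: almost extremal sets converge to caps, with no rate. Quantitative stability was known for convex bodies [9].

In 2011, Montina [13, Conjecture 2] conjectured that the maximum for the unit sphere of $\mathbb C^n$ is $2^{1-n}$. From this conjecture he derived a lower bound of $2^q-1$ bits for classically simulating the transmission of $q$ qubits. Averaging the real theorem over unitary images of $\mathbb R^n$ gives only the upper bound $\alpha_n=2^{-n/2+o(n)}$.

### 1.2. New results

Let $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$. We regard $\mathbb F^n$ as a right vector space with inner product $x^*y$, and write $\sigma$ for the uniform probability measure on its unit sphere. For a unit vector $\xi$, let $\mathrm{DC}(\xi)$ be the set of unit vectors $x$ with $|\xi^*x|^2>1/2$. It contains no orthogonal pair. Its measure $\alpha(\mathbb F,n)$ satisfies
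$$\alpha(\mathbb R,3)=1-1/\sqrt2,\qquad \alpha(\mathbb C,n)=2^{1-n},\qquad \alpha(\mathbb H,n)=n\,4^{1-n}.$$

**Theorem 1.** *For $n\ge3$ there is $c=c(\mathbb F,n)>0$ such that every measurable subset $A$ of the unit sphere of $\mathbb F^n$ with no orthogonal pair satisfies*
$$\sigma(A)\le\alpha(\mathbb F,n)-c\,\min_\xi\sigma\big(A\,\triangle\,\mathrm{DC}(\xi)\big)^2 .$$
*For every $\mathbb F$ and $n\ge 3$, the exponent $2$ cannot be replaced by a smaller one.*

Over $\mathbb R$, including on $\mathbb S^2$, the new content is the remainder term and its optimality. Over $\mathbb C$ and $\mathbb H$, the bound $\sigma(A)\le\alpha(\mathbb F,n)$ is itself new. This proves Montina's conjecture, whose case $n=2$ is the trivial bound $1/n$.

To state the general theorem, let $K$ be the unitary group of $\mathbb F^n$. For $1\le j\le n-1$, let $\mathrm{Gr}_j$ be the Grassmannian of $j$-dimensional $\mathbb F$-subspaces, with its $K$-invariant probability measure $\mu_j$. Write $P_U$ for the orthogonal projection onto $U$. For a unit vector $\xi$ put
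$$\angle(\xi,U)=\arccos|P_U\xi|,\qquad \mathrm{Cap}_j(\xi,r)=\{U\in\mathrm{Gr}_j:\angle(\xi,U)<r\}.$$
For measurable $f:\mathrm{Gr}_j\to[0,1]$, let $r(f)\in[0,\pi/2]$ be the radius of a cap of measure $\int f\,d\mu_j$.

Let $\nu$ be the $K$-invariant probability measure on $\{(U,V)\in\mathrm{Gr}_k\times\mathrm{Gr}_l:U\perp V\}$. Its marginals are $\mu_k$ and $\mu_l$. A pair of measurable functions $f:\mathrm{Gr}_k\to[0,1]$, $h:\mathrm{Gr}_l\to[0,1]$ is **avoiding** if $f(U)h(V)=0$ for $\nu$-almost all $(U,V)$.

**Theorem 2.** *Let $k,l\ge1$ and $k+l<n$.*

*(i) Every avoiding pair satisfies $r(f)+r(h)\le\pi/2$.*

*(ii) For $\eta>0$ there is $C=C(\mathbb F,n,k,l,\eta)$ with the following property. If $(f,h)$ is avoiding and $\int f,\int h\ge\eta$, then for some unit vector $\xi$,*
$$\|f-1_{\mathrm{Cap}_k(\xi,r(f))}\|_1+\|h-1_{\mathrm{Cap}_l(\xi,r(h))}\|_1\le C\sqrt{\pi/2-r(f)-r(h)} .$$

The indicators of $\mathrm{Cap}_k(\xi,r)$ and $\mathrm{Cap}_l(\xi,\pi/2-r)$ form an avoiding pair, because $U\perp V$ implies $|P_U\xi|^2+|P_V\xi|^2\le1$. Thus (i) is sharp for every value of $r(f)$.

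For $\mathbb F=\mathbb R$ and $k=l=1$, part (i) and its equality case are the main theorem of [10]. To our knowledge, the other cases of (i), and the estimate (ii) in every case, are new.

**Corollary 3 (Erdős–Ko–Rado for Grassmannians).** *Let $2k<n$. There is $c=c(\mathbb F,n,k)>0$ such that every measurable $A\subset\mathrm{Gr}_k$ with no two orthogonal members satisfies*
$$\mu_k(A)\le\mu_k(\mathrm{Cap}_k(\cdot,\pi/4))-c\,\min_\xi\mu_k\big(A\,\triangle\,\mathrm{Cap}_k(\xi,\pi/4)\big)^2 .$$
*The exponent $2$ is optimal.*

**Corollary 4 (Kruskal–Katona for Grassmannians).** *Let $1\le j<k<n$ and $0<t<1$, and put $B_i(\xi,t)=\{U\in\mathrm{Gr}_i:|P_U\xi|^2\le t\}$. Let $A\subset\mathrm{Gr}_k$ be measurable with $\mu_k(A)=\mu_k(B_k(\xi,t))$. If a measurable set $A'\subset\mathrm{Gr}_j$ contains every $j$-dimensional subspace of every member of $A$, then*
$$\mu_j(A')\ge\mu_j(B_j(\xi,t)).$$
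*Equality holds exactly when $A=B_k(\xi',t)$ and $A'=B_j(\xi',t)$ up to null sets, for some $\xi'$.*

For comparison, Klain and Rota [12] proved a Sperner theorem for real Grassmannians, and Chowdhury and Patkós [3] proved a shadow theorem for subspaces over finite fields.

### 1.3. Method and credit

The proof of Theorem 2(i) follows the strategy of [10]. One finds an extremal pair by compactness, an idea that goes back to [6]. One then deforms the pair by $g$ and $(g^*)^{-1}$, and combines the second variation with the fact that caps maximize a second moment.

We add three ingredients.

- The Jacobian of the linear action on any Grassmannian contains the Poisson kernel of Caffarelli and Silvestre [2]. This gives a system of differential equations valid for all $\mathbb F$ and all ranks. It replaces the contraction identity of [10].
- Hopf's strong maximum principle excludes degenerate extremizers.
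- A quadratic penalization, of the kind used in the theory of viscosity solutions, gives the sharp stability estimate when combined with the Hessian at a pair of caps.

The stability constants are not explicit, because one step uses compactness. No computer calculation is used.

## 2. Notation and compactness

Throughout Sections 2–5, put
$$\beta=\dim_{\mathbb R}\mathbb F,\qquad m=n-k-l\ge1,\qquad G=\mathrm{GL}(n,\mathbb F),\qquad g^{-*}=(g^*)^{-1}.$$
The $n\times n$ matrices form a real Euclidean space with inner product $\langle M,N\rangle=\operatorname{Re}\operatorname{tr}(M^*N)$ and norm $|M|$. We use the spectral theorem, the polar decomposition and the cyclicity of $\operatorname{Re}\operatorname{tr}$, all of which hold over $\mathbb H$ too. By the polar decomposition, left multiplication by $K$ acts transitively on the connected components of $G$.

The group $G$ acts on pairs of functions by
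$$g\cdot(f,h)=(f\circ g^{-1},\,h\circ g^*).$$
The map $(U,V)\mapsto(gU,g^{-*}V)$ is a diffeomorphism of the manifold of orthogonal pairs, so it preserves $\nu$-null sets. Hence the action preserves avoidance.

Call an avoiding pair **nontrivial** if $\int f>0$ and $\int h>0$. This property is also preserved. In a nontrivial pair neither function is a.e. constant, since a positive constant would force the other function to vanish. In particular, both integrals lie in $(0,1)$.

**Lemma 5.** *The set of avoiding pairs is weakly sequentially compact in $L^2(\mu_k)\times L^2(\mu_l)$.*

*Proof.* We use a standard argument about convolution powers; compare [14]. Fix an orthogonal decomposition $\mathbb F^n=U_0\oplus W\oplus V_0$ with dimensions $k,m,l$. Let $H_1,H_2$ be the identity components of the stabilizers of $U_0,V_0$ in $K$. Let $\Pi_i$ be the orthogonal projection on $L^2(K)$ given by averaging over right translations by $H_i$. We claim that $\Pi_1\Pi_2$ is compact.

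The Lie algebras of $H_1$ and $H_2$ span the skew-Hermitian matrices whose $(U_0,V_0)$ block vanishes. For $x\in U_0$, $y\in V_0$ and a unit vector $z\in W$,
$$[xz^*-zx^*,\ zy^*-yz^*]=xy^*-yx^*.$$
So these Lie algebras generate that of $K$, and $H_1,H_2$ generate the identity component of $K$.

Consequently, for some $N$ the multiplication map $(H_1\times H_2)^N\to K$ has an image of positive Haar measure. By Sard's theorem it is a submersion somewhere. It is real analytic on a connected manifold, so it is a submersion almost everywhere. It therefore sends Haar measure to an absolutely continuous measure.

Thus $(\Pi_1\Pi_2)^N$ is convolution with an $L^1$ function. It is a norm limit of Hilbert–Schmidt operators, and hence compact. The self-adjoint operator $\Pi_2\Pi_1\Pi_2=(\Pi_1\Pi_2)^*(\Pi_1\Pi_2)$ then has a compact $N$-th power, so it is compact. The claim follows.

Put $\tilde f(\kappa)=f(\kappa U_0)$ and $\tilde h(\kappa)=h(\kappa V_0)$ for $\kappa\in K$. Then
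$$\int f(U)h(V)\,d\nu=\langle\tilde f,\tilde h\rangle_{L^2(K)}=\langle\tilde f,\Pi_1\Pi_2\tilde h\rangle_{L^2(K)} .$$
By the claim, this expression is jointly continuous along weakly convergent sequences. The $[0,1]$-valued functions form a weakly sequentially compact set, so the lemma follows. ∎

## 3. The action of the linear group

For a smooth function $F$ on $G$, let $\nabla F(g)$ and $\nabla^2F(g)$ denote the gradient and Hessian at $M=0$ of $M\mapsto F((I+M)g)$. For a Hermitian matrix $p$ define
$$L_pF=\sum_E\nabla^2F(Ep,E),$$
where $E$ runs over any real orthonormal basis of the space of matrices.

Right multiplication by $p$ is self-adjoint, and it is positive definite when $p$ is. So $L_p$ is elliptic for positive definite $p$. If $p=\xi\xi^*$ with $|\xi|=1$, then $L_pF(g)$ is the Euclidean Laplacian at $v=0$ of
$$v\mapsto F((I+v\xi^*)g),\qquad v\in\mathbb F^n\cong\mathbb R^{\beta n}.$$

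For a bounded measurable real function $f$ on $\mathrm{Gr}_j$, define
$$u_f(g)=\int f(g^{-1}U)\,d\mu_j(U),\qquad X(f)=\beta\int f(U)\,(nP_U-jI)\,d\mu_j(U).$$
The function $u_f$ is left $K$-invariant. The matrix $X(f)$ is Hermitian and traceless.

**Lemma 6.** *The function $u_f$ is smooth, and the following hold.*

*(a) $\nabla u_f(g)=-X(f\circ g^{-1})$.*

*(b) $L_pu_f=(\beta j+\beta-2)\langle\nabla u_f,p\rangle$ for every Hermitian $p$.*

*(c) If $\nabla u_f\equiv0$ on $G$, then $f$ is a.e. constant.*

*Proof.* Write $\operatorname{Det}$ for the factor by which a linear map multiplies real volume. The tangent space of $\mathrm{Gr}_j$ at $U$ is $\operatorname{Hom}(U,\mathbb F^n/U)$. The differential of $g$ sends $T$ to $\bar g\,T\,(g|_U)^{-1}$, where $\bar g$ is the induced map of quotients. Its Jacobian is therefore
$$J_g(U)=\frac{(\operatorname{Det}\bar g)^j}{\operatorname{Det}(g|_U)^{n-j}}=\frac{(\operatorname{Det}g)^j}{\operatorname{Det}(g|_U)^{n}},\qquad\text{and}\qquad u_f(g)=\int fJ_g\,d\mu_j. \tag{1}$$
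This proves smoothness. Since $u_f(g'g)=u_{f\circ g^{-1}}(g')$, it suffices to prove (a) and (b) at $g=I$.

(a) By (1), $J_{I+M}(U)=1+\beta\langle jI-nP_U,M\rangle+O(|M|^2)$.

(b) By linearity in $p$, we may take $p=\xi\xi^*$ with $|\xi|=1$. Write $v=x+\xi(y-1)$ with $x\perp\xi$ and $y\in\mathbb F$. The map $g=I+v\xi^*$ fixes $\xi^\perp$ pointwise and sends $\xi$ to $\xi y+x$. Hence $\operatorname{Det}g=|y|^\beta$.

Almost every $U$ is not contained in $\xi^\perp$. For such $U$, put $U'=U\cap\xi^\perp$, and let $W$ be the orthogonal complement of $U'$ in $\xi^\perp$. Then $\dim_{\mathbb F}W=n-j$, and $U=U'\oplus(\xi+z)\mathbb F$ for a unique $z\in W$. The component of $g(\xi+z)$ orthogonal to $U'$ is $\xi y+z+P_Wx$. Thus
$$J_g(U)=|y|^{\beta j}\left(\frac{1+|z|^2}{|y|^2+|z+P_Wx|^2}\right)^{\beta n/2}.$$

Put $d=\beta j$, $N=\beta n$, $t=|y|$ and $\zeta=z+P_Wx\in W\cong\mathbb R^{N-d}$. Up to a factor independent of $v$, the Jacobian is $\Psi=t^dR^{-N}$, where $R^2=t^2+|\zeta|^2$. We have $(\Delta_\zeta+\partial_t^2)R^{-N}=N(d+1)R^{-N-2}$, so
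$$(\Delta_\zeta+\partial_t^2)\Psi=d(d-1)t^{d-2}R^{-N}+\big(N(d+1)-2dN\big)t^dR^{-N-2}=\frac{d-1}{t}\,\partial_t\Psi .$$
On functions of $t=|y|$, the Laplacian in $y$ is $\partial_t^2+(\beta-1)t^{-1}\partial_t$. At $v=0$ we have $t=1$, and hence $\Delta_vJ_g=(d+\beta-2)\partial_tJ_g$. At that point $\partial_t$ is the derivative in the matrix direction $\xi\xi^*$. Integrating against $f$ gives (b).

(c) The function $u_f$ is locally constant and left $K$-invariant, so it equals a constant $c$. For a continuous probability density $\chi$ on $K$, put $f_\chi(U)=\int\chi(\kappa)f(\kappa^{-1}U)\,d\kappa$. Then $f_\chi$ is continuous, and
$$u_{f_\chi}(g)=\int\chi(\kappa)u_f(g\kappa)\,d\kappa=c.$$
Fix $V\in\mathrm{Gr}_j$. As $t\downarrow0$, we have $(P_V+tP_{V^\perp})U\to V$ whenever $U\cap V^\perp=0$, which holds for almost every $U$. Dominated convergence gives $f_\chi(V)=c$. Letting $\chi$ run through an approximate identity gives $f=c$ a.e. ∎

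### Caps

We parametrize caps by $s=\log\tan r$, and put
$$D_j(\xi,s)=\mathrm{Cap}_j(\xi,\arctan e^s),\qquad \Phi_j(s)=\mu_j(D_j(\xi,s)),\qquad\varphi_j=\Phi_j' .$$
The variable $\tau(U)=|P_U\xi|^2$ has the beta distribution with parameters $\beta j/2$ and $\beta(n-j)/2$. Also $D_j(\xi,s)=\{\tau>(1+e^{2s})^{-1}\}$. It follows that $\Phi_j:\mathbb R\to(0,1)$ is an increasing diffeomorphism, and that $\varphi_j(s)$ is proportional to $e^{\beta(n/2-j)s}(\cosh s)^{-\beta n/2}$. Therefore
$$\frac{\varphi_j'(s)}{\varphi_j(s)}=\beta\Big(\frac n2-j-\frac n2\tanh s\Big). \tag{2}$$

For a Hermitian matrix $Q$, let $D_j[Q]$ be the set of $U\in\mathrm{Gr}_j$ that contain a vector $x$ with $x^*Qx>0$. Since $|P_U\xi|$ is the maximum of $|\xi^*x|$ over unit vectors $x\in U$,
$$D_j(\xi,s)=D_j[Q_{\xi,s}],\qquad\text{where}\quad Q_{\xi,s}=e^{2s}\xi\xi^*-(I-\xi\xi^*). \tag{3}$$
Note that $Q_{\xi,s}^{-1}=Q_{\xi,-s}$ and $gD_j[Q]=D_j[g^{-*}Qg^{-1}]$.

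**Lemma 7.** *Let $D=D_j(\xi,s)$. Then*
$$X(1_D)=\varphi_j(s)\,\frac{n\xi\xi^*-I}{n-1}. \tag{4}$$
*If $f:\mathrm{Gr}_j\to[0,1]$ has $\int f=\Phi_j(s)$, then*
$$1-\frac{\xi^*X(f)\xi}{\varphi_j(s)}\ \ge\ c\,\|f-1_D\|_1^2, \tag{5}$$
*where $c>0$ is uniform for $s$ in a bounded interval.*

*Proof.* By (3), $\exp(-\varepsilon\xi\xi^*)D=D_j(\xi,s+\varepsilon)$. Differentiating the measure of this set and using Lemma 6(a) gives $\xi^*X(1_D)\xi=\varphi_j(s)$. The matrix $X(1_D)$ is Hermitian and traceless, and it commutes with every unitary map fixing $\xi$. This gives (4).

Put $t=(1+e^{2s})^{-1}$. Since $\int(1_D-f)=0$,
$$\varphi_j(s)-\xi^*X(f)\xi=\beta n\int(1_D-f)(\tau-t)\,d\mu_j=\beta n\int|1_D-f|\,|\tau-t|\,d\mu_j .$$
For bounded $s$ we have $\mu_j(|\tau-t|\le\varepsilon)\le C\varepsilon$ for all $\varepsilon\ge0$. Taking $\varepsilon=\|f-1_D\|_1/(2C)$ shows that the last integral is at least $\|f-1_D\|_1^2/(4C)$. ∎

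## 4. The maximum principle

Given a nontrivial avoiding pair $(f,h)$, define smooth functions on $G$ by
$$a(g)=\Phi_k^{-1}\Big(\int f\circ g^{-1}\,d\mu_k\Big),\qquad b(g)=\Phi_l^{-1}\Big(\int h\circ g^*\,d\mu_l\Big),\qquad S=a+b,$$
$$Y(g)=\frac{X(f\circ g^{-1})}{\varphi_k(a(g))},\qquad Z(g)=\frac{X(h\circ g^*)}{\varphi_l(b(g))}.$$
Their values at $g$ are the values at $I$ of the corresponding functions for the pair $g\cdot(f,h)$. For this pair $(f,h)$, Theorem 2(i) says that $S(I)\le0$.

The matrices $Y$ and $Z$ are Hermitian and traceless. By (5), their eigenvalues are at most $1$, and hence lie in $[1-n,1]$. Let $\lambda(g)\in[0,1]$ be the largest eigenvalue of $Y(g)$. It vanishes exactly when $Y(g)=0$.

**Lemma 8.** *We have $\nabla a=-Y$ and $\nabla b=Z$. Put $T=\tanh a+\tanh b$. There is $C_0=C_0(n)$ such that, at every point of $G$ and for every Hermitian $p$,*
$$\Big|L_pS-\beta\Big\langle m(Y-Y^2)+\frac n2\,T\,Y^2,\ p\Big\rangle\Big|\le C_0\,|p|\,|\nabla S| . \tag{6}$$

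*Proof.* We have $\Phi_k(a)=u_f$. Define $h^\perp(W)=h(W^\perp)$ on $\mathrm{Gr}_{n-l}$. Since $(g^{-1}W)^\perp=g^*(W^\perp)$, we have $\Phi_l(b)=u_{h^\perp}$. Also $X(h^\perp)=-X(h)$. The gradient formulas now follow from Lemma 6(a).

The chain rule gives
$$L_pu_f=\varphi_k(a)L_pa+\varphi_k'(a)\langle Y^2,p\rangle,$$
and similarly for $b$. Apply Lemma 6(b) with $j=k$ and $j=n-l$, and use (2). With $\gamma=\beta n/2+\beta-2$, the result is
$$L_pa-\gamma\langle\nabla a,p\rangle=\beta\Big\langle\Big(\frac n2-k\Big)(Y-Y^2)+\frac n2(\tanh a)Y^2,\ p\Big\rangle,$$
$$L_pb-\gamma\langle\nabla b,p\rangle=\beta\Big\langle\Big(\frac n2-l\Big)(Z-Z^2)+\frac n2(\tanh b)Z^2,\ p\Big\rangle .$$
Add these identities. Since $Z-Y=\nabla S$ and $Y,Z$ are bounded in terms of $n$, replacing $Z$ by $Y$ causes an error $O_n(|p||\nabla S|)$. ∎

Because $T=\tanh a-\tanh(-b)$,
$$T\text{ has the sign of }S,\qquad |T|\le|S|. \tag{7}$$

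We use the following form of Hopf's strong maximum principle [8, Theorem 3.5]. Let $L=\sum a_{ij}(x)\partial_i\partial_j$ be uniformly elliptic, with bounded coefficients, on a Euclidean ball. Suppose that $F\le0$ is $C^2$ and satisfies $LF\ge-C(|DF|+|F|)$. If $F$ vanishes at an interior point, then $F\equiv0$.

**Proposition 9.** *Let $(f,h)$ be a nontrivial avoiding pair. Suppose that $S$ attains its maximum over $G$ at $I$, and that $S_0:=S(I)\ge0$. Then $S_0=0$ and $\lambda(I)=1$. Moreover, $f$ and $h$ are a.e. the indicators of caps with a common axis.*

*Proof.* Let $g$ be any point with $S(g)=S_0$. Let $\xi$ be a unit eigenvector of $Y(g)$ for $\lambda=\lambda(g)$. At $g$ we have $\nabla S=0$ and $L_{\xi\xi^*}S\le0$. So (6) gives
$$m\lambda(1-\lambda)+\frac n2\,T\lambda^2\le0 .$$
Both terms are nonnegative, by (7). Thus at every maximum point,
$$\text{either }\lambda=0,\qquad\text{or }\lambda=1\text{ and }S_0=0. \tag{8}$$

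Let $\mathcal M=\{g:S(g)=S_0,\ Y(g)=0\}$. This set is closed and left $K$-invariant. We show that it is open.

On a small ball around a point of $\mathcal M$, the eigenvalues of $Y$ lie in $[-1/4,1/4]$. Apply (6) at each point $g$ of this ball with $p=p(g)=I+2Y(g)$. The resulting operator $L_p$ is uniformly elliptic. Since $\operatorname{tr}Y=0$,
$$\langle Y-Y^2,p\rangle=\operatorname{tr}(Y+Y^2-2Y^3)=\operatorname{tr}\big(Y^2(I-2Y)\big)\ge0 .$$
Also $\langle Y^2,p\rangle$ is nonnegative and bounded, and $T\ge\min(S,0)\ge S-S_0$ by (7). Hence
$$L_p(S-S_0)\ge-C\big(|\nabla S|+|S-S_0|\big).$$
By Hopf's principle, $S\equiv S_0$ on the ball. Since $\lambda\le1/4$ there, (8) gives $Y\equiv0$ on the ball. So $\mathcal M$ is open.

If $\mathcal M$ were nonempty, it would therefore equal $G$. Lemma 6(c) would then make $f$ a.e. constant, which is impossible in a nontrivial avoiding pair. So $\mathcal M$ is empty, and (8) gives $S_0=0$ and $\lambda(I)=1$.

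Finally, $Y(I)=Z(I)$ because $\nabla S(I)=0$. Apply (5) to $f$ and to $h$, with $\xi$ a unit eigenvector of this matrix for the eigenvalue $1$. Both functions are a.e. indicators of caps with axis $\xi$. ∎

**Proof of Theorem 2(i).** Suppose that an avoiding pair has $r(f)+r(h)>\pi/2$. Then it is nontrivial, and the functional
$$\mathcal S(f,h)=\Phi_k^{-1}\Big(\int f\Big)+\Phi_l^{-1}\Big(\int h\Big)$$
is positive on it. Choose $\theta\in(0,1)$ such that $\mathcal S(\theta f,\theta h)>0$.

The avoiding pairs with values in $[0,\theta]$ form a $G$-invariant set, which is weakly sequentially compact by Lemma 5. On this set, $\mathcal S$ is weakly continuous with values in $[-\infty,\infty)$. It therefore attains a positive maximum, necessarily at a nontrivial pair. For that pair, $S$ has a positive global maximum at $I$. This contradicts Proposition 9. ∎

Applying Theorem 2(i) to each pair $g\cdot(f,h)$, we obtain
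$$S\le0\text{ on all of }G\text{, for every nontrivial avoiding pair.} \tag{9}$$
In particular, Proposition 9 applies whenever $S(I)=0$.

## 5. Sharp stability

For an invertible Hermitian matrix $Q$, write $\mathbf c[Q]=(1_{D_k[Q]},1_{D_l[Q^{-1}]})$. This pair does not change when $Q$ is multiplied by a positive number, and
$$g\cdot\mathbf c[Q]=\mathbf c[g^{-*}Qg^{-1}]. \tag{10}$$
The extremal pairs of caps are the pairs $\mathbf c[Q_{\xi,s}]$. Let $\mathcal N_\xi$ be the real vector space of traceless Hermitian matrices $M$ with $M\xi=0$. It is nonzero because $n\ge3$.

**Lemma 10.** *Let $S^\circ$ be the function $S$ of the pair $\mathbf c[Q_{\xi,s}]$. Then $\nabla S^\circ(I)=0$, and for $M\in\mathcal N_\xi$,*
$$\nabla^2S^\circ(I)(M,M)=-c_1|M|^2,\qquad c_1=\frac{\beta mn}{(n-1)\dim\mathcal N_\xi}>0 .$$

*Proof.* Write $Q=Q_{\xi,s}$ and $p=I-\xi\xi^*$. By (9), $S^\circ\le0=S^\circ(I)$. So the gradient vanishes at $I$, and the Hessian $\mathcal H$ there is negative semidefinite. In particular, the matrices $M$ with $\mathcal H(M,M)=0$ form a linear subspace $\mathcal K$.

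A matrix $M$ lies in $\mathcal K$ if $e^{tM}\cdot\mathbf c[Q]$ is an extremal pair of caps for all real $t$. By (10), this holds in each of the following cases.

- $M$ is skew-Hermitian. Then $e^{tM}$ rotates the caps.
- $M=p$. Then $e^{tM}$ replaces $s$ by $s+t$.
- $M=Q^{-1}N$ with $N$ skew-Hermitian. Then $M^*Q+QM=0$, so $e^{tM}$ preserves $Q$.

For $x\perp\xi$ and $N=\xi x^*-x\xi^*$, we have $N+Q^{-1}N=(1+e^{-2s})\xi x^*$. Hence $\xi x^*\in\mathcal K$.

The number $L_pS^\circ(I)$ is the trace of $\mathcal H$ on $\{M:M\xi=0\}$. This space is the orthogonal sum of four subspaces: $\{\xi x^*:x\perp\xi\}$, the skew-Hermitian matrices annihilating $\xi$, the line $\mathbb Rp$, and $\mathcal N_\xi$. The first three lie in $\mathcal K$. By (4), $Y(I)$ equals $-1/(n-1)$ on $\xi^\perp$. So (6) gives
$$\operatorname{tr}\big(\mathcal H|_{\mathcal N_\xi}\big)=L_pS^\circ(I)=\beta m\langle Y-Y^2,p\rangle=-\frac{\beta mn}{n-1}.$$

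The form $\mathcal H$ is invariant under conjugation by unitary maps fixing $\xi$. Every $M\in\mathcal N_\xi$ is conjugate in this way to a real diagonal matrix, in a fixed orthonormal basis of $\xi^\perp$. A permutation-invariant quadratic form on $\{x\in\mathbb R^{n-1}:\sum x_i=0\}$ is a multiple of $\sum x_i^2$. Hence $\mathcal H(M,M)$ is a constant multiple of $|M|^2$ on $\mathcal N_\xi$, and the trace determines the constant. ∎

**Proof of Theorem 2(ii).** Constants $c,C$ depend only on $\mathbb F,n,k,l,\eta$. We use a small radius $\rho\in(0,1/2)$, and constants $C_\rho$ may also depend on $\rho$. All smallness conditions on $\rho$ involve only constants of the first kind. The norm $\|\cdot\|_1$ of a pair is the sum of the two $L^1$ norms.

Put $\delta=-S(I)\ge0$. The hypothesis bounds $a(I)$ and $b(I)$ from below, and (9) then bounds them from above. Hence $\delta$ is comparable to
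$$\pi/2-r(f)-r(h)=\arctan e^{-b(I)}-\arctan e^{a(I)}.$$
It suffices to find $\xi_1,s_1$ such that
$$\|(f,h)-\mathbf c[Q_{\xi_1,s_1}]\|_1\le C\sqrt\delta. \tag{11}$$
Indeed, caps with a common axis are nested, so changing the radii to $r(f)$ and $r(h)$ at most doubles the error. The case $\delta=0$ follows from Proposition 9. Assume $\delta>0$.

*Step 0: uniform bounds.* Let $\Omega=\{g:|g-I|\le1/2\}\subset G$. On $\Omega$, the Jacobians in (1) are bounded above and away from zero, and have bounded derivatives of each order. For all nontrivial avoiding pairs with $|a(I)|,|b(I)|\le C$, we therefore have the following uniform facts.

- The functions $a,b$ and their derivatives up to order three are bounded on $\Omega$. To bound $a$ and $b$ themselves, apply the Jacobian bounds to $f$, $1-f$, $h^\perp$ and $1-h^\perp$.
- Elements of $\Omega$ and their inverses change $L^1$ distances by at most a bounded factor.
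- The matrix $\nabla S(I)=Z(I)-Y(I)$ is a Lipschitz function of the pair in the $L^1$ norm. This is immediate from the definitions of $Y$ and $Z$.

All pairs used below satisfy such a bound on $a(I)$ and $b(I)$, independently of $\rho$.

Apply Taylor's formula to $S(I+c\nabla S(I))\le0$, with $c$ small. It gives $0\ge-\delta+\frac c2|\nabla S(I)|^2$. Thus
$$|\nabla S(I)|\le C\sqrt\delta. \tag{12}$$

*Step 1: a lower bound for $\lambda$.* There is $\delta_0>0$, independent of the pair, such that $\delta\le\delta_0$ implies $\lambda(I)\ge3/4$. Otherwise, take a sequence of counterexamples with $\delta\to0$. The integrals of $f,h$ and the matrix $X(f)$ are weakly continuous. So Lemma 5 gives a nontrivial avoiding pair with $S(I)=0$ and $\lambda(I)\le3/4$, contrary to Proposition 9.

For $\delta>\delta_0$, estimate (11) is trivial. So assume $\delta\le\delta_0$. By Step 0, $Y=-\nabla a$ is uniformly Lipschitz on $\Omega$. Hence, for small $\rho$,
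$$\lambda(g)\ge1/2\qquad\text{whenever }|g-I|\le\rho.$$

*Step 2: a nearby linear image is close to a pair of caps.* Let $g_0$ maximize
$$S(g)-2\delta\rho^{-2}|g-I|^2\qquad\text{over }|g-I|\le\rho .$$
This function equals $-\delta$ at $I$. By (9), it is at most $-2\delta$ on the boundary. So $g_0$ is an interior point, and
$$-\delta\le S(g_0)\le0,\qquad|\nabla S(g_0)|\le C_\rho\delta,\qquad\nabla^2S(g_0)(M,M)\le C_\rho\delta|M|^2\quad\text{for all }M .$$

Let $\xi$ be a unit eigenvector of $Y(g_0)$ for $\lambda=\lambda(g_0)$. Then $L_{\xi\xi^*}S(g_0)\le C_\rho\delta$, and $T(g_0)\ge-\delta$ by (7). Inequality (6) gives $m\lambda(1-\lambda)\le C_\rho\delta$. Since $\lambda\ge1/2$ and $Z-Y=\nabla S$, it follows that
$$1-\xi^*Y(g_0)\xi\le C_\rho\delta,\qquad1-\xi^*Z(g_0)\xi\le C_\rho\delta .$$
Put $s=a(g_0)$, so that $|b(g_0)+s|\le\delta$. Applying (5) to both members of $g_0\cdot(f,h)$ gives
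$$\|g_0\cdot(f,h)-\mathbf c[Q_{\xi,s}]\|_1\le C_\rho\sqrt\delta.$$
By (10) and Step 0,
$$\|(f,h)-\mathbf c[Q_1]\|_1\le C_\rho\sqrt\delta,\qquad\text{where }Q_1=g_0^*Q_{\xi,s}g_0 . \tag{13}$$

*Step 3: removing the linear distortion.* We have $|Q_1-Q_{\xi,s}|\le C\rho$. For small $\rho$, the eigenvalues of $Q_1$ can therefore be written as $q_1,-q_2,\dots,-q_n$, where all $q_i>0$ and
$$|q_1-e^{2s}|\le C\rho,\qquad|q_i-1|\le C\rho\quad(i\ge2).$$
Let $\xi_1,\dots,\xi_n$ be corresponding orthonormal eigenvectors, and let $q$ be the geometric mean of $q_2,\dots,q_n$. Define
$$s_1=\frac12\log\frac{q_1}{q},\qquad M=-\frac12\sum_{i\ge2}\log\Big(\frac{q_i}{q}\Big)\,\xi_i\xi_i^* .$$
Then $M\in\mathcal N_{\xi_1}$ and $|M|+|s_1-s|\le C\rho$. Also $Q_1=q\,e^{-M}Q_{\xi_1,s_1}e^{-M}$, so
$$\mathbf c[Q_1]=e^M\cdot\mathbf c[Q_{\xi_1,s_1}].$$

Let $S^\circ$ be the function $S$ of $\mathbf c[Q_{\xi_1,s_1}]$, and put $\psi(t)=S^\circ(e^{tM})$ for $0\le t\le1$. Lemma 10 gives $\psi'(0)=0$ and $\psi''(0)=-c_1|M|^2$. Step 0 gives $|\psi'''|\le C|M|^3$. Since $|M|\le C\rho$, we can now fix $\rho$ so small that
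$$\psi'(1)\le-\frac{c_1}2|M|^2 .$$

On the other hand, $\psi'(1)=\langle\nabla S^\circ(e^M),M\rangle$. The matrix $\nabla S^\circ(e^M)$ is $Z(I)-Y(I)$ for the pair $\mathbf c[Q_1]$. By (13) and Step 0, it differs from $\nabla S(I)$ by at most $C\sqrt\delta$. By (12), we get $|\psi'(1)|\le C\sqrt\delta\,|M|$. Comparing the two estimates yields
$$|M|\le C\sqrt\delta .$$

The maps $e^{\pm M}$ fix $\xi_1$, preserve $\xi_1^\perp$, and change lengths in $\xi_1^\perp$ by factors between $e^{-|M|}$ and $e^{|M|}$. By (3), for all $j$ and $t$,
$$D_j(\xi_1,t-|M|)\subset e^{\pm M}D_j(\xi_1,t)\subset D_j(\xi_1,t+|M|).$$
Hence $\|\mathbf c[Q_1]-\mathbf c[Q_{\xi_1,s_1}]\|_1\le C|M|\le C\sqrt\delta$. Together with (13), this proves (11). ∎

## 6. Consequences and optimality

### 6.1. The inequalities in Theorem 1 and Corollary 3

Let $2k<n$, and put $\alpha=\Phi_k(0)$, the measure of a cap of radius $\pi/4$. We claim that whenever $(f,f)$ is avoiding,
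$$\int f\,d\mu_k\le\alpha-c\,\min_\xi\|f-1_{D_k(\xi,0)}\|_1^2 . \tag{14}$$

By Theorem 2(i), $\varepsilon:=\alpha-\int f\ge0$. If $\varepsilon\ge\alpha/2$, then (14) holds with $c=\alpha/2$. Otherwise $\pi/2-2r(f)\le C\varepsilon$. Theorem 2(ii), with $\eta=\alpha/2$, then gives a unit vector $\xi$ with
$$\|f-1_{D_k(\xi,0)}\|_1\le C\sqrt\varepsilon+\varepsilon\le C'\sqrt\varepsilon.$$
This proves (14). Taking $f=1_A$ gives the inequality in Corollary 3.

For Theorem 1, we may assume that $A$ is Borel, by passing to a subset of the same measure. For $U\in\mathrm{Gr}_1$, let $f(U)$ be the proportion of the unit sphere of $U$ that lies in $A$. Then $(f,f)$ is avoiding, and
$$\int f\,d\mu_1=\sigma(A),\qquad\|f-1_{D_1(\xi,0)}\|_1=\sigma(A\,\triangle\,\mathrm{DC}(\xi)).$$
So (14) with $k=1$ is the required inequality. The listed values of $\alpha(\mathbb F,n)$ are the probabilities that a beta variable with parameters $\beta/2$ and $\beta(n-1)/2$ exceeds $1/2$. ∎

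### 6.2. The exponent 2 is optimal

We use an odd perturbation of a cap, as in the classical construction of bodies of constant width.

Let $2k<n$, fix $\xi$, and put $D=D_k(\xi,0)$. Almost every $U\in\mathrm{Gr}_k$ contains a unique shortest vector of the form $\xi+z(U)$ with $z(U)\perp\xi$, and satisfies $|z(U)|=\tan\angle(\xi,U)>0$. We discard all other $U$. By unitary invariance, $\omega(U)=z(U)/|z(U)|$ is uniform on the unit sphere $\Sigma$ of $\xi^\perp$, and is independent of $|z(U)|$.

Let $\phi:\Sigma\to\mathbb R$ be odd, $1$-Lipschitz and not identically zero. Since $\dim\Sigma\ge1$, the normalized measure $\vartheta$ of its support can be made as small as we wish. Define
$$A_\varepsilon=\{U:\log|z(U)|<\varepsilon\phi(\omega(U))-\varepsilon^2/4\}.$$

*There is no orthogonal pair in $A_\varepsilon$.* Take two members, with data $z,\omega$ and $z',\omega'$, and put $d=|\omega+\omega'|$. Then $\phi(\omega)+\phi(\omega')\le d$, and $-\operatorname{Re}(\omega^*\omega')=1-d^2/2\le e^{-d^2/2}$. Therefore
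$$-\operatorname{Re}(z^*z')<\exp\big(\varepsilon d-\varepsilon^2/2-d^2/2\big)\le1 .$$
So $(\xi+z)^*(\xi+z')=1+z^*z'\ne0$.

*The measure deficit is $O(\varepsilon^2)$.* Since $\phi$ is odd,
$$\mu_k(A_\varepsilon)=\int_\Sigma\Phi_k\big(\varepsilon\phi(\omega)-\varepsilon^2/4\big)\,d\omega=\alpha-O(\varepsilon^2).$$

*The distance from every cap of radius $\pi/4$ is at least a constant times $\varepsilon$.* Let $\Theta=\{U:\omega(U)\in\operatorname{supp}\phi\}$. Conditioning on $\omega$ in the same way shows that, for small $\varepsilon$,
$$\mu_k(A_\varepsilon\triangle D)\ge c_\phi\varepsilon,\qquad\mu_k\big((A_\varepsilon\triangle D)\setminus\Theta\big)\le C\varepsilon^2, \tag{15}$$
where $c_\phi>0$.

Let $D'=D_k(\xi',0)$ and $t=\arccos|\xi^*\xi'|$. By unitary invariance, $\Lambda(t)=\mu_k(D\triangle D')$ depends only on $t\in[0,\pi/2]$. The function $\Lambda$ is continuous, and it is subadditive by the triangle inequality. It is positive for $t>0$, because by (4) a cap determines its axis. For $t>0$, choose an integer $N$ with $Nt\in[\pi/4,\pi/2]$. Then $N\Lambda(t)\ge\Lambda(Nt)$, which gives $\Lambda(t)\ge ct$.

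On the other hand, $D\triangle D'\subset\{|\angle(\xi,U)-\pi/4|\le t\}$. By independence, the part of $D\triangle D'$ inside $\Theta$ has measure at most $C\vartheta t$. These constants $c,C$ do not depend on $\phi$. Fix $\phi$ with $\vartheta$ so small that this part has measure at most $\Lambda(t)/2$, for every $\xi'$. Then (15) gives both
$$\mu_k(A_\varepsilon\triangle D')\ge c_\phi\varepsilon-\Lambda(t)\qquad\text{and}\qquad\mu_k(A_\varepsilon\triangle D')\ge\tfrac12\Lambda(t)-C\varepsilon^2 .$$
Adding the first inequality to twice the second gives
$$3\mu_k(A_\varepsilon\triangle D')\ge c_\phi\varepsilon-2C\varepsilon^2\qquad\text{for every }\xi'.$$

Letting $\varepsilon\to0$ shows that Corollary 3 fails with any exponent below $2$. For $k=1$, the unit vectors on the lines of $A_\varepsilon$ give the same conclusion for Theorem 1. ∎

### 6.3. Proof of Corollary 4

Write $t=\sin^2r$ with $0<r<\pi/2$. Let $f$ be the indicator of $\mathrm{Gr}_j\setminus A'$, and let $h$ be the indicator of $\{V^\perp:V\in A\}\subset\mathrm{Gr}_{n-k}$. Since $U\perp V^\perp$ means $U\subset V$, the pair $(f,h)$ is avoiding. Also $j+(n-k)<n$.

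The orthogonal complements of the members of $B_k(\xi,t)$ form a cap of radius $r$, up to a null set. Hence $r(h)=r$, and Theorem 2(i) gives $r(f)\le\pi/2-r$. The complement of $\mathrm{Cap}_j(\xi,\pi/2-r)$ is $B_j(\xi,t)$, so this is the required inequality.

If equality holds, Proposition 9 shows that $f$ and $h$ are a.e. indicators of caps with a common axis. This is the stated description of $A$ and $A'$. The converse is immediate. ∎
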